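# The Brunet–Derrida–Mueller–Munier conjectures for the stochastic Fisher–KPP equation, with and without a seed bank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Fisher–KPP equation with Wright–Fisher noise of variance of order $1/N$, with or without dormancy. We determine the front speed up to $o(\log^{-3}N)$. This proves the conjectured $3\log\log N$ correction and identifies the next constant. On the time scale $\log^3N$, the front position and the frequencies of neutral labels converge jointly to a Lévy process and the Bolthausen–Sznitman Fleming–Viot process. The results are new even for the classical equation.

## 1. Introduction

Blath, Hammer and Nie [BHN] introduced the stochastic Fisher–KPP equation with a seed bank. Without mutation, and after rescaling, it reads

$$
\begin{aligned}
\partial_tu_1&=u_1''+c(u_2-u_1)+u_1(1-u_1)+\sqrt{2u_1(1-u_1)/N}\,\dot W,\\
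\partial_tu_2&=c'(u_1-u_2),\qquad u_1(0,x)=u_2(0,x)=1_{x\le0}.
\end{aligned}\tag{1}
$$

Here $u_1,u_2\in[0,1]$ are the frequencies of a beneficial allele among active and dormant individuals, $\dot W$ is space-time white noise, and $c\ge0$, $c'>0$ are fixed. Weak existence, uniqueness in law and a moment duality are proved in [BHN]. For $c=0$ the first line is the classical stochastic Fisher–KPP equation. In that case the second component should be deleted everywhere below.

Put $\Theta(\mu)=\mu+c\mu/(c'+\mu)$ and define $\Lambda(\lambda)>0$ by $\Theta(\Lambda(\lambda))=1+\lambda^2$. Since $\Theta$ is increasing and concave, $\Lambda''>0$. Set

$$
v_*=\min_{\lambda>0}\frac{\Lambda(\lambda)}\lambda=\frac{\Lambda(\gamma)}\gamma,\qquad \sigma=\frac{\Lambda''(\gamma)}2,\qquad T_N=\frac{\log^3N}{2\pi^2\sigma\gamma^2}.
$$

For $c=0$ we have $v_*=2$ and $\gamma=\sigma=1$.

### Previous results

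For $c=0$, Brunet and Derrida [BD] predicted that noise lowers the speed by $\pi^2/\log^2N$. Brunet, Derrida, Mueller and Munier [BDMM1, BDMM2] then predicted:

- a further correction $6\pi^2\log\log N/\log^3N$ to the speed;
- the law of the front's fluctuations on the time scale $\log^3N$;
- a Bolthausen–Sznitman genealogy on the same scale.

Mueller and Sowers [MS] proved that the speed exists for small noise. The best asymptotic result is due to Mueller, Mytnik and Quastel [MMQ]:

$$v_N=2-\pi^2/\log^2N+O(\log\log N/\log^3N).$$

Their bounds do not determine the sign of the last term.

The predicted genealogy was proved for branching Brownian motion with absorption by Berestycki, Berestycki and Schweinsberg [BBS]. The predicted fluctuations were proved for $N$-particle branching Brownian motion by Maillard [M]. For Wright–Fisher SPDEs, Etheridge, Forien, Hughes and Penington [EFHP] recently obtained the fluctuations of fully pushed fronts. That class excludes (1), and they describe the genealogical conjectures as out of reach.

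For $c>0$, the speed without noise was bounded in [BHN] and identified as $v_*$ in [BHJN]. I know of no earlier asymptotics with noise.

### New results

**Theorem 1.** For every $N$ there is a number $v_N$ such that
$$t^{-1}E\int|u_1(t,x)-1_{x\le v_Nt}|\,dx\to0\qquad(t\to\infty).$$
As $N\to\infty$,

$$
v_N=v_*-\frac{\pi^2\sigma\gamma}{\big(\log N+3\log\log N+C_*+o(1)\big)^2},
$$

with $C_*$ given by (8). For $c=0$,
$$C_*=\gamma_E+\log\frac{m^2}{2\pi^2}.$$
Here $\gamma_E$ is Euler's constant, and $m$ is the unique number such that a translate of the minimal-speed Fisher–KPP wave equals $(mx+o(1))e^{-x}$ as $x\to\infty$.

For $c=0$ and large $N$, this $v_N$ is the speed studied in [MS, MMQ], because the width of the interface is tight [MS].

To describe ancestry, we label the carriers of the allele at time $T_N$. Fix a probability vector $p_0=(p_0^1,\dots,p_0^n)$. For $t\ge T_N$ write $u=\sum_ju^j$, where $u^j\ge0$, $u_1^j$ is continuous, $u^j(T_N)=p_0^ju(T_N)$, and

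$$
\partial_tu^j_1=(u_1^j)''+c(u_2^j-u_1^j)+u_1^j(1-u_1)+\dot M^j,\qquad \partial_tu_2^j=c'(u_1^j-u_2^j).
$$

The martingale measures $M^j,M^l$ have covariance $\frac2Nu_1^j(1_{j=l}-u_1^l)\,dx\,dt$. These are the usual tracer dynamics; see [DF] for $c=0$. The next theorem applies to every solution.

Let $(\mathsf X_t,p_t)$ be the Markov process started at $(0,p_0)$ with generator

$$
\mathcal BG(x,p)=\int_0^1\Big[\sum_jp^jG\big(x-\log(1-z),(1-z)p+z\mathbf e^j\big)-G(x,p)+\log(1-z)\,\partial_xG(x,p)\Big]\frac{dz}{z^2},
$$

where $\mathbf e^j$ is the $j$th unit vector. Thus, at rate $z^{-2}dz$, one family takes over a fraction $z$ of the population and the front jumps by $-\log(1-z)$.

**Theorem 2.** Let $R(t)=\sup\{x:u_1(t,x)=1/2\}$ and $\hat t=(1+t)T_N$. As $N\to\infty$,

$$
\Big(\gamma\big(R(\hat t)-R(T_N)-v_NtT_N\big),\ \Big(\frac{u_1^j}{u_1}(\hat t,R(\hat t))\Big)_{j\le n}\Big)_{t\ge0}\longrightarrow(\mathsf X_t,p_t)_{t\ge0}
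$$

in the sense of finite-dimensional distributions.

The process $\mathsf X$ is a centred Lévy process whose $l$th cumulant is $t\,l!\,\zeta(l)$ for $l\ge2$, as predicted in [BDMM1]. The process $p$ is the Fleming–Viot process dual to the Bolthausen–Sznitman coalescent. Since (1) has no individuals, we prove the genealogical prediction in this forward form. We do not prove convergence of cumulants when $t\to\infty$ is taken before $N\to\infty$.

### Method

We integrate $u$ against a deterministic wave $w$ that faces the opposite way and is cut off at a point $y$. This gives a quantity $Z_y$. In the drift of $e^{-Z_y}$, the fluctuations at the tip cancel exactly. The remaining term is generated where $u$ is of order one, and there the equation is nearly deterministic. We bound this term pathwise, show by an entropy identity that the tip is usually empty, and deduce local equilibrium.

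Several ingredients have precedents:

- The cancellation reflects the self-duality of Athreya and Swart [AS].
- Weights like $w$ appear in Hallatschek's tuned models [H], and cut-off waves appear in [MMQ].
- Sine-weighted sums are central in [BBS, M].
- Identity (7) is of the kind used in [BBD].
- Lemma 5 is modelled on the parabolic Carleson estimate.

### Notation

Put $\kappa=c/c'$, $e_1=(1,0)$, $|u|=u_1+\kappa u_2$ and $\langle f,g\rangle=\int(f_1g_1+\kappa f_2g_2)\,dx$. The operator
$$\mathcal Gg=\big(g_1''+c(g_2-g_1),\ c'(g_1-g_2)\big)$$
is symmetric for this pairing. Let $r(\lambda)=(1,c'/(c'+\Lambda(\lambda)))$ and $r=r(\gamma)$.

Constants $C$ do not depend on $N$ or on time, and $N$ is large. "W.h.p." means with probability tending to one. Limits of random quantities are in probability.

## 2. Preliminaries

### Existence of the speed

The functions $e^{\Lambda(\lambda)t\pm\lambda x}r(\lambda)$ solve the linearised equation. By comparison,

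$$
Eu_i(t,x)\le Ce^{-\gamma(x-v_*t)},\qquad E[1-u_i(t,x)]\le e^{x+t}.\tag{2}
$$

Let $\mu_i(t)=\int(Eu_i(t,x)-1_{x\le0})\,dx$. Then
$$\mu_1'=c(\mu_2-\mu_1)+E\int u_1(1-u_1),\qquad \mu_2'=c'(\mu_1-\mu_2).$$
Hence

$$
E\int_0^T\!\!\int u_1(1-u_1)=\mu_1(T)+\kappa\mu_2(T)\le(1+\kappa)v_*T+C.\tag{3}
$$

Also $(\mu_1-\mu_2)'\ge-(c+c')(\mu_1-\mu_2)$, which gives
$$0\le\mu_1(t)-\mu_2(t)\le C(\mu_2(t+1)-\mu_2(t)).$$

We use the duality of [BHN, Theorem 1.7]. It says that $E\prod_\alpha(1-u_{i_\alpha}(t,x_\alpha))$ is the probability that on/off branching coalescing Brownian motion, started from the particles $(x_\alpha,i_\alpha)$, has no particle in $(-\infty,0]$ at time $t$. This Markov process is invariant under translations and reflection.

Let $\hat R_t$ be its rightmost position. Duality gives $Eu_i(t,x)=P_{(0,i)}(\hat R_t\ge x)$, so $\hat R_t$ has mean $\mu_i(t)$. It also shows that deleting particles decreases $\hat R_t$ stochastically.

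Keeping only the rightmost particle shows that $\mu_2=\min_i\mu_i$ is superadditive (for $c=0$, use $\mu_1$). So both $\mu_i(t)/t$ converge to one limit $v_N$. Repeating the deletion at multiples of $t_0$ bounds $\hat R_t$ below by a sum of increments with conditional means at least $\min_i\mu_i(t_0)$ and bounded variances. Thus $E(\hat R_t/t-v_N)_-\to0$. Since the means converge, $\hat R_t/t\to v_N$ in $L^1$. This is the first assertion of Theorem 1.

### The tilted motion

Let $(Y,I)$ be the process on $\mathbb R\times\{1,2\}$ with generator

$$
\mathcal Ag=\Big(g_1''+(v_*-2\gamma)g_1'+cr_2(g_2-g_1),\ \ v_*g_2'+\tfrac{c'}{r_2}(g_1-g_2)\Big).
$$

This is the linearised operator in the frame of speed $v_*$, conjugated by $e^{-\gamma x}r$. Let $\tau_\ell$ be the exit time of $Y$ from $(0,\ell)$. For $s,\ell\ge1$ the following hold.

**(Y1)** $P(\sup_{s'\le s}|Y_{s'}-Y_0|\ge\ell)\le Cs/\ell^2$. Starting from $x\in[0,\ell]$, we have $P(Y_{\tau_\ell}=\ell)\le C(1+x)/\ell$ and $E\tau_\ell\le C(1+x)\ell$.

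**(Y2)** Apart from a part of mass at most $C/s$, the law of $Y_s$ has density at most $C/\sqrt s$. The laws of $(Y_s,I_s)$ started from $(x,i)$ and $(x',i')$ differ by at most $C(1+|x-x'|)/\sqrt s$ in total variation.

**(Y3)** Almost surely, $\int_0^\infty1_{\{Y_s\le0,\,I_s=1\}}\,ds=\infty$.

*Proof.* The stationary law of $I$ is proportional to $(1,\kappa r_2^2)$. Since $\Theta'(\gamma v_*)=1+\kappa r_2^2$ and $\Lambda'(\gamma)=v_*$, we have $v_*(1+\kappa r_2^2)=2\gamma$. So the mean drift vanishes, and $Y+h(I)$ is a martingale for a suitable function $h$. Its predictable bracket grows at a rate bounded above and below. Doob's inequality and optional stopping give (Y1).

By (Y1), $Y$ reaches every negative level. The strong Markov property then gives (Y3).

Given $I$, the variable $Y_s$ is Gaussian, with variance twice the time spent in state 1. This time exceeds $s/C$ except with probability $C/s$. Two copies of $I$ can be coupled to agree after a time with exponential tails, and comparing the two Gaussians gives (Y2). ∎

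## 3. The cut-off wave

Let $P_v(\lambda)=\lambda^2+1-\Theta(v\lambda)$. At $v=v_*$ it has a double zero at $\gamma$. Define $a$ and $\beta$ by

$$
\frac1{P_{v_*}(\lambda)}=\frac a{(\lambda-\gamma)^2}+\frac{a\beta}{\lambda-\gamma}+O(1),\qquad\text{so that}\qquad \frac1a=\sigma(1+\kappa r_2^2).
$$

For $v$ slightly below $v_*$, the double zero splits into $\gamma_v\pm\mathrm i\omega$. Taylor expansion gives

$$
\gamma_v=\gamma+O(\omega^2),\qquad v=v_*-\sigma\omega^2/\gamma+O(\omega^4).\tag{4}
$$

If $c>0$ there is one more zero $\lambda_3$. It is negative, since the product of the three zeros is $-c'/v$. The function on $[0,\infty)$ with Laplace transform $1/P_v$ is therefore

$$
K(x)=a_ve^{\gamma_vx}\big(\omega^{-1}\sin\omega x+\beta_v\cos\omega x\big)+b_ve^{\lambda_3x},
$$

where $(a_v,\beta_v)=(a,\beta)+O(\omega^2)$, $b_v$ is bounded, $K(0)=0$ and $K'(0)=1$. Extend $K$ by zero to $x<0$, and let $K_*$ be its limit as $v\uparrow v_*$.

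**From now on, set**

$$
L=\gamma^{-1}(\log N+3\log\log N),\qquad\omega=\pi/L,
$$

**and let $v$ be the corresponding speed in (4).**

We will also use *arches*. For a complex zero $\lambda$ of $P_{v'}$ with $\operatorname{Im}\lambda>0$, consider
$$(\operatorname{Im}\lambda)^{-1}\operatorname{Im}\big[e^{\lambda x}\big(1,c'/(c'+v'\lambda)\big)\big].$$
Keep each component on its first interval of positivity in $[0,\infty)$ and set it to zero elsewhere. The resulting $\psi$ satisfies $\mathcal G\psi-v'\psi'+\psi_1e_1\ge0$ as a distribution. Indeed, the kinks are convex, and on the support of either component the truncation only increases the other.

**Lemma 3.** There is a continuous nondecreasing $w=(w_1,w_2)$, with $w_2\le w_1$, that vanishes on $(-\infty,0]$, tends to $(1,1)$, and solves

$$\mathcal Gw-vw'+w_1(1-w_1)e_1=0\quad\text{on }(0,\infty).$$

There are also a constant $m>0$ and a strictly decreasing travelling wave $U$ of speed $v_*$ for the noiseless equation, both independent of $N$, such that

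$$
U_1(x)=am(x-\beta)e^{-\gamma x}+\int K_*(z-x)U_1(z)^2\,dz.\tag{5}
$$

The integral is $O(e^{-4\gamma x/3})$. With $\delta=w_1'(0+)$:

**(a)** $N\delta L^3\to m/\gamma^3$, and $w_1/\delta\to K_*$ locally uniformly.

**(b)** On $[0,L]$, $w_i(x)=\delta e^{\gamma x}(ar_i\omega^{-1}\sin\omega x+O(1))$. On $[1,L]$, $w_i(x)\asymp\delta e^{\gamma x}(1+\min(x,L-x))$. In particular $w_i\asymp1$ on $[L,\infty)$.

**(c)** $\int_0^zw_1(1-w_1)\le Cw_1(z)$ for all $z\ge0$.

**(d)** For each $\epsilon>0$ and large $N$, $|w_i'-\gamma w_i|\le\epsilon w_i+C_\epsilon(w_i^2+\delta1_{[0,C_\epsilon]})$.

*Proof.* **Existence.** The second equation says $w_2(x)=\int_0^\infty\frac{c'}ve^{-c'z/v}w_1(x-z)\,dz$. The first says

$$w_1=(1+c+v\partial-\partial^2)^{-1}(cw_2+2w_1-w_1^2),$$

with a Dirichlet condition at $0$. This map preserves order and preserves nondecreasing functions. Its iterates from $1_{x>0}$ decrease to a solution.

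The solution is nonzero. The complex zeros persist when the linear growth rate is lowered slightly below $1$, and a small multiple of the corresponding arch is a subsolution. Being monotone and nonzero, $w$ tends to $(1,1)$. The equation bounds $w'$ and $w''$ on $(0,\infty)$ uniformly in $N$. Integrating it gives

$$
\int_0^zw_1(1-w_1)\le(1+\kappa)vw_1(z)+\delta.\tag{6}
$$

**Proof of (d).** Suppose $N\to\infty$, $x_N\to\infty$ and $w_1(x_N)\to0$. Normalise $(w_1,w_1',w_2)(x_N+\cdot)$ by its norm at $0$. A subsequence converges to a nonzero, nonnegative, nondecreasing solution on $\mathbb R$ of the linearised equation at speed $v_*$. Its first component has the form $(A_0+A_1x)e^{\gamma x}+A_2e^{\lambda_3x}$. Monotonicity and positivity force $A_1=A_2=0$.

Hence $|w_i'-\gamma w_i|\le\epsilon w_i$ wherever $x\ge M$ and $w_1\le1/M$, for some $M=M(\epsilon)$. On $[0,M]$, both $w$ and $w'$ are $O(\delta)$. Where $w_1\ge1/M$, both components are bounded below. This proves (d).

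**Location of the wave.** Let $w_1(\ell)=1/2$. Taking Laplace transforms gives $P_v\widehat{w_1}=\delta+\widehat{w_1^2}$. Thus

$$
w_1=\delta K+K*w_1^2,\qquad\delta=-\int w_1(x)^2e^{-(\gamma_v+\mathrm i\omega)x}\,dx.\tag{7}
$$

If $\ell$ stayed bounded along a subsequence, $\delta$ would become negative. So $\ell\to\infty$. By (6), $w_1$ passes from $1/M$ to $1/2$ within a bounded distance. With the preceding paragraph this gives $w_1(x)\le Ce^{2\gamma(x-\ell)/3}$, and hence $|K*w_1^2|(x)\le Ce^{4\gamma(x-\ell)/3}$.

Along a subsequence, $w(\ell-\cdot)$ converges to a nonincreasing wave $U$ of speed $v_*$ from $1$ to $0$. It is analytic, hence strictly decreasing. Shift $\ell$ by a constant so that $\int xe^{\gamma x}U_1^2=0$, and put $m=\int e^{\gamma x}U_1^2$. By dominated convergence,

$$\int w_1(\ell-x)^2e^{(\gamma_v+\mathrm i\omega)x}\,dx$$

has real part $m+o(1)$ and imaginary part $o(\omega)$. By (7), $\delta\sim me^{-\gamma_v\ell}$, and $\ell$ is within $o(1)$ of an odd multiple of $L$. If $\ell\ge3L-1$, the first identity in (7) would give $w_1(3L/2)<0$. So $\ell=L+o(1)$.

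Now (7) gives (a) and the expansion in (b). Evaluating it at $\ell-x$ and passing to the limit gives (5). The two-sided bound in (b) follows from the expansion away from the endpoints. Near $0$ it follows from (a) and monotonicity, and near $L$ from convergence to $U$. Finally, (c) follows from (6) and (b) for $z\ge1$, and from monotonicity for $z\le1$.

**Independence of the subsequence.** By (5), $e^{\gamma x}U_i(x)/r_i=amx+O(1)$ for $x\ge0$. Given another limit $\tilde U$, translate it so that the leading coefficients agree. Then $g_i=e^{\gamma x}(U_i-\tilde U_i)/r_i$ is bounded and solves $\mathcal Ag=(U_1+\tilde U_1)g_1e_1$. The Feynman–Kac formula and (Y3) give $g=0$. The condition $\int xe^{\gamma x}U_1^2=0$ fixes the translation. ∎

Define $x_*$ and $C_*$ by

$$
e^{\gamma x_*}=\frac{2\pi^2\sigma\gamma^3}{am^2},\qquad C_*=\gamma_E-\gamma(\beta+x_*).\tag{8}
$$

## 4. Pathwise estimates

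Let $\mathcal W$ solve $\partial_t\mathcal W=\mathcal W''-\mathcal W+\sqrt{2u_1(1-u_1)/N}\,\dot W$ with $\mathcal W(0)=0$. Define $\mathcal W^j$ in the same way from $M^j$, starting at time $T_N$.

**Lemma 4.** For integers $T\ge1$,
$$\sum_{l=1}^TP\Big(\sup_{[l-1,l]\times\mathbb R}|\mathcal W|>N^{-2/5}\Big)\le CT/N^3.$$
W.h.p., $|\mathcal W^j|\le N^{-2/5}$ on $[T_N,L^4]\times[-L^5,L^5]$.

*Proof.* Let $k_z$ be the kernel of the stochastic convolution at the space-time point $z$. Standard heat kernel bounds give $\|k_z\|_2^2\le C$, and $\|k_z-k_{z'}\|_2^2\le C|z-z'|^{1/2}$ for $|z-z'|\le2$. By the Burkholder and Jensen inequalities,

$$E|\mathcal W(z)-\mathcal W(z')|^{30}\le CN^{-15}|z-z'|^7\iint(k_z^2+k_{z'}^2)\,E[u_1(1-u_1)].$$

The same bound without the factor $|z-z'|^7$ holds for $E|\mathcal W(z)|^{30}$. On a unit square, Sobolev embedding gives

$$\sup|\mathcal W|^{30}\le C\int|\mathcal W|^{30}+C\iint\frac{|\mathcal W(z)-\mathcal W(z')|^{30}}{|z-z'|^5}.$$

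Sum over the unit squares of $[0,T]\times\mathbb R$. Since $\int k_z(s,y)^2dz\le C$, (3) bounds the expected sum by $CTN^{-15}$. Markov's inequality gives the first claim. For $\mathcal W^j$, bound the variance density by $2/N$ and sum over the polynomially many squares. ∎

Call a time $t\ge2L^2$ **quiet** if $|\mathcal W|\le N^{-2/5}$ on $[t-2L^2,t]\times\mathbb R$. On that window, $\bar u=u-\mathcal We_1$ is a mild solution of

$$
\partial_t\bar u=\mathcal G\bar u+(1-u_1)\bar u_1e_1+O(N^{-2/5}).\tag{9}
$$

In particular, on $[t-L^2,t]\times\mathbb R$ the function $\bar u_1$ is uniformly continuous, and it is $C$-Lipschitz in space.

Given a quiet $t$ and a point $y$, write
$$g_i^\sharp(s,x)=e^{\gamma x}g_i(t-s,\,y+x-v_*s)/r_i.$$
For $g=u$ and $q=u_1$, the Feynman–Kac formula for (9) gives

$$
g_i^\sharp(s,x)=E_{x,i}\Big[g^\sharp_{I_\tau}(s+\tau,Y_\tau)\,e^{-\int_0^\tau q\,1_{\{I=1\}}}\Big]+O(N^{-1/6}).\tag{10}
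$$

The expectation is over $(Y,I)$ only, and $q$ is evaluated along the path in the original coordinates. The formula holds for every stopping time $\tau\le L^2-s$ before which $Y$ stays in $[-L,L/5]$. The error is at most $CL^2N^{-2/5}e^{\gamma L/5}$.

Formula (10) also holds for $g=u-\tilde U$ and $q=u_1+\tilde U_1$, where $\tilde U$ is any translate of $U(x-v_*t)$. It holds for $g=u^j$ and $q=u_1$ wherever $|\mathcal W^j|\le N^{-2/5}$.

Define the position $\xi=\xi(t)$ of the bulk by

$$
B(y)=L^{-3}\int_0^{L/2}xe^{\gamma x}|u|(t,y+x)\,dx,\qquad\xi=\sup\{y:B(y)\ge1\}.
$$

It is finite, and $B(\xi)=1$.

**Lemma 5.** If $t$ is quiet and $y\ge\xi$, then

$$u_i(t,y+x)\le C(1+x)e^{-\gamma x}\qquad(0\le x\le L/10).$$

In particular, $u_i(t,\cdot)\le N^{-1/11}$ on $[\xi+L/10,\infty)$.

*Proof.* Take $y=0$ and put $f=u^\sharp$.

**Step 1: the present mass controls the past mass.** Let $v'$ be the speed that corresponds to the frequency $4\omega$, and let $\psi$ be its arch. Then $\psi_i\le Cxe^{\gamma x}1_{[0,L/4+C]}$. Also $\psi_i\ge xe^{\gamma x}/C$ on $[C,L/5]$, and on all of $[0,L/5]$ when $i=1$.

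Put $\tilde u(s,x)=u(t-s,x-v's)$. For $s\le L^2$ this frame differs from that of $f$ by $O(1)$. Let $b\ge0$ be minimal such that $\tilde u_1\le L^{-2}$ on $[0,L^2]\times[b,\infty)$. It is finite, by (2) and the uniform continuity of $\bar u_1$.

For $z\ge b$, test (9) against $\psi(\cdot-z)$ moving at speed $v'$. On its support the nonlinear loss rate is at most $L^{-2}$. Since $B\le1$ on $[0,\infty)$, we obtain for $s\le L^2$

$$
\langle\tilde u(s),\psi(\cdot-z)\rangle\le e\,\langle u(t),\psi(\cdot-z)\rangle+N^{-1/8}\le CL^3e^{-\gamma\min(z,L/10)}.
$$

If $b>0$, then $\tilde u_1(s,b)=L^{-2}$ for some $s$. By the Lipschitz bound, the left side at $z=b$ is then at least $L^{-6}/C$. Hence $b\le C\log L$. Taking $z=b$, or $z=x+1-L/5$ when that is larger, gives

$$
\int_{C\log L}^{L/6}xf_i(s,x)\,dx\le CL^3,\qquad\int_x^{x+1}\tilde u_i(s,\cdot)\le L^Ce^{-\gamma\min(x,L/5)}.\tag{11}
$$

**Step 2: a polynomial bound.** Start the process with generator $\mathcal G$ in state 1. Its displacement at time $1$ has density at most $Ce^{-x^2/4}$, because the inverse square root of its active time is integrable. So (9) and (11) give $\tilde u_1(s,x)\le L^Ce^{-\gamma\min(x,L/5)}$ for $s\le L^2-1$.

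The value $\tilde u_2(s,x)$ is an exponentially weighted average of $\tilde u_1(s+\theta,x+v'\theta)$ over $0\le\theta\le L^2/4$, up to an error $e^{-c'L^2/4}$. It therefore obeys the same bound for $s\le L^2/2$. Thus $f\le L^{C_0}$ on $[0,L^2/2]\times(-\infty,L/6]$, for some constant $C_0$.

**Step 3: improvement to $f\le CL$.** Let $\ell_j=2^{-j}L/20$, and let $M_j$ be the supremum of $f$ over

$$s\le L^2/4+\ell_1^2+\dots+\ell_j^2,\qquad x\le L/10+\ell_1+\dots+\ell_j.$$

Fix a small $\eta>0$ and suppose $\ell_j\ge\sqrt L$. Apply (10) for time $\eta\ell_j^2$, stopping if $Y$ moves by $\ell_j$. Split the spatial integral of $f$ at $0$ and at $\eta\ell_j$. Using (Y1), (Y2), (11) and $f\le Ce^{\gamma x}$, we get

$$
M_{j-1}\le C+C\eta M_j+\frac C{\sqrt\eta\,\ell_j}\Big(1+\eta\ell_jM_j+\frac{L^3}{\eta\ell_j}\Big)\le C\sqrt\eta\,M_j+C_\eta4^jL.
$$

Choose $\eta$ so that $C\sqrt\eta\le2^{-2C_0-3}$. Iterating $\frac12\log_2L-O(1)$ times and using Step 2 gives $M_0\le CL$.

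**Step 4.** Apply (10) with $\tau=\tau_{L/10}\wedge(L^2/4)$. Since $f(s,0)\le C$, (Y1) gives $f_i(0,x)\le C+CL\cdot C(1+x)/L$. ∎

## 5. The Laplace functional

**From now on we work in the frame of speed $v$**, writing $u(t,x)$ for $u(t,x+vt)$, and likewise for $u^j$, $\xi$ and $R$.

In the next display, $u$ is evaluated at $(t,y+x)$ and $w$ at $x$ inside each integral:

$$
\begin{gathered}
Z_y=N\langle u,w\rangle,\qquad Q_y=N\!\int u_1(1-u_1)w_1^2,\\
V_{1,y}=N\!\int u_1w_1^2,\qquad V_{2,y}=\kappa N\!\int u_2w_2^2,\\
D_y=N\!\int u_1^2w_1(1-w_1)-N\delta u_1(t,y).
\end{gathered}
$$

Test (1) against $w$; mollification and (2) justify this. The kink of $w_1$ produces the last term of $D_y$. We obtain

$$
dZ_y=(Q_y-D_y)\,dt+dM_y,\qquad d\langle M_y\rangle=2Q_y\,dt,\qquad\dot V_{2,y}\le cV_{1,y}-c'V_{2,y}.\tag{12}
$$

Thus **$e^{-Z_y}$ has drift $e^{-Z_y}D_y$**, and $Q_y$ has cancelled.

The map $y\mapsto Z_y$ decreases continuously from $\infty$ to $0$. Put $X(t)=\sup\{y:Z_y\ge1\}$. Lemma 3(b) gives

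$$
Z_{y-1}\le C(1+Z_y),\qquad Z_y\ge\frac NC\int_{y+L}^\infty|u|.\tag{13}
$$

By (2), $EZ_y\le CNe^{Ct-\gamma y}$ and $E\int_{-\infty}^0(1-u_1)\le C(1+t)$. With (13), this gives, for each fixed $\alpha>0$,

$$
E\int|e^{-\alpha Z_y}-1_{y>0}|\,dy+E\int Z_ye^{-Z_y/2}\,dy+E|X(t)|\le C(t+L).\tag{14}
$$

This bound and the next lemma justify all uses of Fubini's theorem below.

**Lemma 6.** Fix $\alpha>0$ and $h\ge0$. Put $g=w_1(1-w_1(\cdot-h))$ and

$$\bar D_y=N\int u_1(t,y+x)^2g(x)\,dx+N\delta|u|(t,y),$$

so that $|D_y|\le\bar D_y$. At all times, $\int e^{-\alpha Z_y}\bar D_y\,dy\le C$. At quiet times, for every $M\ge0$,

$$L^3\int_{|y-\xi|\ge M}e^{-\alpha Z_y}\bar D_y\,dy\le C\big(e^{-\gamma M/2}+N^{-1/12}\big).$$

*Proof.* Let $0\le\hat u_i\le\min(u_i,\eta)$. We first estimate the integral with $\hat u$ in place of $u$ in $\bar D$, leaving $Z$ unchanged.

By Lemma 3(c), $\int_0^zg\le Cw_1(z)$. The function $z\mapsto e^{-\alpha Z_{x-z}}$ is nonincreasing, so its integral against $g$ is at most $C$ times its integral against $w_1'$. The first term therefore contributes at most

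$$C\eta\int e^{-\alpha Z_y}(-\partial_yZ_y)\,dy\le C\eta.$$

By (13), $Z_y\ge C^{-1}N(\int_y^\infty|\hat u|-CL\eta)$. Changing variables to $\int_y^\infty|\hat u|$ shows that the second term contributes at most $CN\delta(L\eta+1/N)$. Taking $\eta=1$ proves the first claim.

Now let $t$ be quiet. From $B(\xi)=1$ and Lemma 3(a,b),

$$
Z_y\ge e^{\gamma(\xi-y)}/C\qquad(\xi-L/4\le y\le\xi-1).\tag{15}
$$

So $y\le\xi-L/4$ contributes at most $Ce^{-N^{1/5}}$, by the first claim with $\alpha/2$ in place of $\alpha$. Write $u=\check u+\hat u$, where $\check u=u1_{x\le\xi+L/10}$. The estimate above applies to $\hat u$ with $\eta=N^{-1/11}$. For $\check u$, Lemma 5 and $w_1\le C\delta(1+x)e^{\gamma x}$ give

$$
N\int\check u_1^2\,w_1(\cdot-y)+N\delta|\check u|(y)\le CL^{-3}(1+|y-\xi|)e^{-\gamma(y-\xi)}.\tag{16}
$$

Integrating this bound and using (15) finishes the proof. ∎

Next we show that the tip is usually empty. Put $S=L^{5/2}$, $\mathcal Q=\int e^{-Z_y}Q_y\,dy$, and for $t\ge2S$,

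$$\iota(t)=P\big(\text{some time in }[t-S,t]\text{ is not quiet}\big)+E\Big[1\wedge\int_{t-S}^t\mathcal Q\,ds\Big].$$

**Lemma 7.** As $N\to\infty$,

$$\text{(i)}\quad \limsup_{T\to\infty}\frac1T\int_{2S}^T\iota(t)\,dt\to0,\qquad\qquad\text{(ii)}\quad \sup_{2S\le t\le L^4}\iota(t)\to0.$$

*Proof.* Let $H=\int Z_ye^{-Z_y}dy\ge0$. By (12), its drift is

$$-\mathcal Q-\int(1-Z_y)e^{-Z_y}D_y\,dy.$$

By Lemmas 4 and 6, the long-time average of $E\mathcal Q$ is at most $CL^{-3}$. Since $SL^{-3}\to0$, (i) follows.

For (ii), put $J_i=\int e^{-Z_y}V_{i,y}\,dy$ and $\tilde H=H+J_2/(4+4c)$. Let $\tau$ be the first time that $\sup_x|\mathcal W|$ exceeds $N^{-2/5}$. Define

$$F(t)=E[\tilde H(t);\tau>t],\qquad j(t)=E[J_1+J_2;\tau>t].$$

At quiet times,
$$V_{1,y}-2Q_y=N\int u_1(2u_1-1)\,w_1(\cdot-y)^2\le N\int\check u_1^2\,w_1(\cdot-y).$$
So (15) and (16) give

$$J_1\le2\mathcal Q+CL^{-3}+e^{-N^{1/5}}\int Z_ye^{-Z_y/2}\,dy.$$

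By (12) and $V_{2,y}\le Z_y$, the drift of $J_2$ at quiet times is at most $cJ_1-c'J_2+CL^{-3}$. Since $\tilde H\ge0$, killing at $\tau$ only decreases it. Using (14), for $2L^2\le s\le t\le2L^4$ we obtain

$$
F(t)-F(s)\le-\frac1C\int_s^tj+CL^{-3}(t-s).\tag{17}
$$

On the other hand, $\gamma H-1=\int e^{-Z_y}(\gamma Z_y+\partial_yZ_y)\,dy$. At quiet times, Lemma 3(d) gives

$$|\gamma H-1|\le\epsilon H+C_\epsilon(J_1+J_2+L^{-3}).$$

Here the term $\delta1_{[0,C_\epsilon]}$ is bounded by Lemma 6, using that $e^{-Z_y}$ increases in $y$. Thus for each $\epsilon>0$ and large $N$,

$$|\gamma F(t)-1|\le\epsilon+C_\epsilon j(t)\qquad(2L^2\le t\le2L^4).$$

Insert this in (17). Since $F(2L^2)\le CL^2$, Gronwall's inequality gives $\gamma F\le1+2\epsilon$ on $[S,2L^4]$.

Given $t\in[2S,L^4]$, (17) then provides $t'\in[t,t+S]$ with $j(t')\le C/S$. For that time, $\gamma F(t')\ge1-2\epsilon$. Applying (17) on $[t-S,t']$ gives $\int_{t-S}^tj\le C\epsilon+o(1)$. Since $\mathcal Q\le J_1$, this proves (ii). ∎

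## 6. Local equilibrium

Define $Z_y^j$ as $Z_y$ with $u^j$ in place of $u$, and put $p_N^j(t)=Z^j_{X(t)}(t)$. These numbers sum to one.

**Proposition 8.** Let $t=t_N\ge2S$ satisfy $\iota(t_N)\to0$, and write $X=X(t)$. Then $|\xi(t)-X|\le C$ w.h.p., and locally uniformly in $x$ and $y$,

$$Z_{X+y}(t)\to e^{-\gamma y},\qquad u_1(t,X+x)\to U_1(x-x_*).$$

If $T_N+2S\le t_N\le L^4$, then also

$$Z^j_{X+y}(t)-p_N^j(t)e^{-\gamma y}\to0,\qquad u_1^j(t,X+x)-p_N^j(t)U_1(x-x_*)\to0.$$

*Proof.* Translate so that $X(t-S)=0$. This translation is measurable at time $t-S$. Write $V_i=V_{i,0}$. W.h.p. all times in $[t-S,t]$ are quiet. We repeatedly use the fact that a continuous martingale whose bracket tends to zero tends to zero uniformly.

**Step 1: $Z_0$ is nearly constant and the tip is empty.** As long as $Z_0\le2$, (15) gives $\xi\le C$. Lemma 5 then yields

$$
u_i(s,x)\le C(1+x)e^{-\gamma x}\ \text{ on }[0,L/10],\qquad N\int u_1^2w_1+|D_0|\le CL^{-3}.\tag{18}
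$$

By (13) and the monotonicity of $Q_y$ in $y$, we also have $Q_0\le C\mathcal Q$. Apply (12), stopped when $Z_0$ reaches $2$. It shows that $Z_0\to1$ uniformly on $[t-S,t]$. So (18) holds w.h.p. on the whole interval.

Since $V_1\le Q_0+CL^{-3}$, the inequality in (12) gives $\int_{t-S/2}^t(V_1+V_2)\,ds\to0$.

Fix $M$, and let $\chi$ rise smoothly from $0$ to $1$ on $[L-M-1,L-M]$. The process $N\int|u|\chi$, its drift and the rate of its bracket are all bounded by $C_M(V_1+V_2)$. So it tends to zero uniformly on $[t-S/2,t]$. On $[M,L-M]$ we have $\delta e^{\gamma x}\le Cw_i/M$. Letting $M\to\infty$ gives

$$
\Xi:=N\int\min(\delta e^{\gamma x},1)\,|u|\,dx\to0\quad\text{uniformly on }[t-S/2,t].
$$

By Lemma 3(b), $|Z_y-e^{-\gamma y}Z_0|\le C_y\Xi$. Hence $Z_y(t)\to e^{-\gamma y}$ and $X(t)\to0$.

**Step 2: the sine profile.** For a fixed integer $l\ge1$, put $\lambda_l=\gamma+\mathrm il\omega$ and

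$$\phi^l=a\omega^{-1}\chi_0\operatorname{Im}\big(e^{\lambda_lx}r(\lambda_l)\big),\qquad A_l=N\delta\langle u,\phi^l\rangle.$$

Here $\chi_0$ is a smooth cutoff, supported in $[1,L]$ and equal to $1$ on $[2,L-1]$. On $[0,L]$ we have $\phi_i^l=e^{\gamma x}(ar_i\omega^{-1}\sin l\omega x+O(1))$. Thus $\delta|\phi_i^l|\le Cw_i$ and $A_1=Z_0+O(\Xi)$.

By (4), $\Lambda(\lambda_l)-v\lambda_l=-\sigma(l^2-1)\omega^2+O(\omega^3)$. Therefore

$$
\mathcal G\phi^l-v(\phi^l)'+\phi_1^le_1=-\sigma(l^2-1)\omega^2\phi^l+O(e^{\gamma x})\big(\omega^21_{[1,L]}+1_{[1,2]}+1_{[L-1,L]}\big).
$$

Together with (18), this gives

$$dA_l=-\sigma(l^2-1)\omega^2A_l\,ds+O(\omega^2\Xi+V_1+V_2+L^{-3})\,ds+dM_l,\qquad d\langle M_l\rangle\le CV_1\,ds.$$

Since $|A_l|\le C$ and $S\omega^2\to\infty$, variation of constants shows that $A_l\to0$ for $l\ge2$, uniformly on $[t-L^2,t]$.

Let $\nu_s$ be the image under $x\mapsto x/L$ of the measure

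$$N\delta a\omega^{-1}\sin(\omega x)\,e^{\gamma x}(u_1+\kappa r_2u_2)(s,x)\,1_{[0,L]}(x)\,dx.$$

Then $\int\frac{\sin l\pi x}{\sin\pi x}\,d\nu_s=A_l+O(\Xi)\to1_{l=1}$. These integrands span the polynomials in $\cos\pi x$. So $\nu_s\to2\sin^2(\pi x)\,dx$ weakly, uniformly in $s\in[t-L^2,t]$.

For fixed $z\ge0$, we have $B(-z)\ge e^{\gamma z}\nu_t([0,1/4])/C$. Hence $\xi(t)\ge-C$ w.h.p.

**Step 3: pointwise convergence at scale $L$.** Let $f=u^\sharp$, based at time $t$ and the current origin. In the moving frame,
$$f_i(s,x)=e^{\gamma x}u_i\big(t-s,\,x-(v_*-v)s\big)/r_i.$$
Fix $\eta\in(0,1/40)$. For $x,x'\in[\eta L/2,3\eta L/2]$, apply (10) for time $\theta L^2$, stopping on exit from $[\eta L/4,2\eta L]$. By (18), $f\le CL$ there and the killing is negligible. For $s\le L^2/2$ and small fixed $\theta$, (Y1) and (Y2) give

$$\frac{|f_i(s,x)-f_{i'}(s,x')|}L\le\frac{C\theta}{\eta^2}+\frac{C(1+|x-x'|)}{\sqrt\theta\,L}+o(1).$$

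So $f/L$ is asymptotically equicontinuous in $x/L$ and independent of the type. The weak convergence in Step 2 therefore gives, uniformly in $s\le L^2/2$,

$$
\frac{f_i(s,\eta L)}L-Ae^{\sigma\omega^2s}\frac{\sin\pi\eta}\pi\to0,\qquad A=\frac{2\pi^2\sigma\gamma^3}m=ame^{\gamma x_*}.\tag{19}
$$

The value of $A$ comes from Lemma 3(a) and $a(1+\kappa r_2^2)=1/\sigma$.

**Step 4: convergence at scale one.** Put $g_i=f_i-e^{\gamma x}U_i(x-x_*)/r_i$. The subtracted function is $Ax+O(1)$ for $x\ge0$. W.h.p., for $s\le2\eta L^2$ and with constants independent of $\eta$:

- $|g|\le C$ for $x\le0$;
- $|g|\le C\eta L$ on $[0,\eta L]$;
- $|g(s,\eta L)|\le C\eta^2L$, by (19).

Apply (10) with $\tau=\tau_{\eta L}\wedge\eta L^2$. By (Y1),

$$|g_i(s,x)|\le C+C\eta(1+x)\qquad(s\le\eta L^2,\ 0\le x\le\eta L).$$

In particular $|g|\le C$ for $x\le1/\eta$. For bounded $s$ and $x$, apply (10) again, with $\tau$ the minimum of $1/\eta$ and the exit time from $(-1/\eta,1/\eta)$:

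$$|g_i(s,x)|\le C\,E_{x,i}\exp\Big(-\int_0^\tau U_1(Y-x_*)1_{\{I=1\}}\Big)+o(1).$$

By (Y3) and the monotonicity of $U_1$, the expectation tends to zero as $\eta\to0$, locally uniformly in $x$. Thus $g\to0$ locally uniformly in $(s,x)$.

**Step 5: labels.** By (14), the region used above lies w.h.p. in the box of Lemma 4. Since $0\le u^j\le u$, the drift of $Z_0^j$ and the rate of its bracket are $O(V_1+L^{-3})$. Hence $Z_0^j$ stays within $o(1)$ of $p^j:=Z_0^j(t-S)$.

All error bounds in Steps 1–3 also hold for $u^j$. They give the same limits multiplied by $p^j$, and in particular $p_N^j(t)-p^j\to0$. Now repeat Step 4 with $g=(u^j-p^ju)^\sharp$. The killing rate is $u_1$, which converges locally uniformly to the wave by Step 4. So again $g\to0$. ∎

## 7. Proofs of the theorems

### The limiting drift

Fix $h_1,\dots,h_n\ge0$ and put $\theta_j=e^{-\gamma h_j}$. Define

$$\mathbf Z_y=\sum_jZ^j_{y+h_j},\qquad\Omega_y=\sum_ju_1^j\,w_1(\cdot-y-h_j).$$

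When $n=1$, these are defined from time $0$. Itô's formula, as in (12), shows that $e^{-\mathbf Z_y}$ has drift $e^{-\mathbf Z_y}\mathbf D_y$, where

$$\mathbf D_y=N\int\Omega_y(u_1-\Omega_y)-N\delta\sum_ju_1^j(t,y+h_j).$$

For real $k$, put

$$\Phi=\int e^{\mathrm ik\gamma y}\,\partial_y\big(e^{-\mathbf Z_y}\big)\,dy,\qquad\mathcal I=\gamma T_N\int e^{\mathrm ik\gamma y}e^{-\mathbf Z_y}\mathbf D_y\,dy.$$

Then $|\Phi|\le1$. Integrating the increments of $\Phi$ by parts in $y$ shows that

$$
\Phi(t)+\frac{\mathrm ik}{T_N}\int^t\mathcal I\,ds\quad\text{is a martingale.}\tag{20}
$$

Let $h=\max_jh_j$ and let $g$ be as in Lemma 6. We have $0\le\Omega_y(u_1-\Omega_y)\le u_1^2\,g(\cdot-y)$. By (13), $\mathbf Z_y\ge Z_y/C-C$. So Lemma 6 gives $|\mathcal I|\le C$ at quiet times, and $|\mathcal I|\le CL^3$ always.

Consider times as in Proposition 8, and write $p=p_N(t)$. For bounded $y$, use that proposition, Lemma 3(a) and the domination from Lemma 5. With $y_j=y+h_j$, we get

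$$
L^3\mathbf D_{X+y}=\frac m{\gamma^3}\sum_jp^j\Big[\int K_*(x-y_j)U_1(x-x_*)^2dx-U_1(y_j-x_*)\Big]+o(1).
$$

By (5) and (8), the right side equals
$$2\pi^2\sigma\sum_jp^j(\beta+x_*-y_j)e^{-\gamma y_j}+o(1).$$
Put $z=(p\cdot\theta)e^{-\gamma y}$ and $\rho_j=\theta_j/(p\cdot\theta)$. Then $\mathbf Z_{X+y}=z+o(1)$ and

$$T_N\mathbf D_{X+y}=z\Big(\log z+\gamma_E-C_*+\sum_jp^j\rho_j\log\rho_j\Big)+o(1).$$

Lemma 6 controls the tails in $y$, because $|\xi-X|\le C$ w.h.p. Changing variables to $z$ gives, uniformly for bounded $k$,

$$
\begin{aligned}
\Phi&=\Gamma(1-\mathrm ik)\,e^{\mathrm ik\gamma X}(p\cdot\theta)^{\mathrm ik}+o(1),\\
\mathcal I&=\Phi\Big[\gamma_E+\frac{\Gamma'}\Gamma(1-\mathrm ik)+\sum_jp^j\rho_j\log\rho_j-C_*\Big]+o(1).
\end{aligned}\tag{21}
$$

### Proof of Theorem 1

Take $n=1$, $h_1=0$ and $k=T_N/T$. Let $t$ be uniform on $[0,T]$ and independent of $u$. All limits in this proof are iterated: first $T\to\infty$, then $N\to\infty$. Proposition 8 holds along every sequence with $\iota(t_N)\to0$. So by Lemma 7(i), it and (21) hold at this random time.

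By (21), $\mathcal I+C_*\Phi\to0$. The convergence is in $L^1$, by Lemma 4 and the bounds on $\mathcal I$. By (20), the function $\varphi(s)=E\Phi(s)$ satisfies

$$\int_0^T\big|\varphi'(s)-\mathrm iC_*T^{-1}\varphi(s)\big|\,ds\to0,\qquad\varphi(0)\to1.$$

Hence $\varphi(s)-e^{\mathrm iC_*s/T}\to0$ uniformly on $[0,T]$. Using (21) again,

$$
E\exp\big(\mathrm i(\gamma T_NX(t)-C_*t)/T\big)\to1.\tag{22}
$$

To compare $X(t)$ with $(v_N-v)t$, we show that there is no hole behind the front. Integrating the wave equation gives $\int U_1(1-U_1)=(1+\kappa)v_*$. By Proposition 8, the front alone therefore exhausts the bound (3). More precisely,

$$\limsup E\int_{-\infty}^{X-M}u_1(1-u_1)\le\epsilon_M:=\int_{|x|>M}\big(U_1(1-U_1)\big)(x-x_*)\,dx.$$

For large $M$, w.h.p. $t$ is quiet and $u_1(t,X-M)>3/4$. By the Lipschitz bound after (9), a point to the left of $X-M$ with $u_1=1/2$ would contribute at least $1/C$ to the integral on the left. So with probability at least $1-C\epsilon_M-o(1)$ there is no such point, and
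$$\int_{-\infty}^X(1-u_1)\le M+1.$$
Moreover $\int_X^\infty u_1\le L+C$ always, by (13).

On this event, $u_1(t,\cdot)$ is within $M+L+C$ of $1_{x\le X}$ in $L^1$. By Section 2, it is within $o(T)$ of $1_{x\le(v_N-v)t}$ as $T\to\infty$ with $N$ fixed. Since $M$ is arbitrary,
$$T_N\big(X(t)-(v_N-v)t\big)/T\to0.$$

Put $\Delta_N=\gamma T_N(v_N-v)-C_*$. Then (22) says that $\int_0^1e^{\mathrm is\Delta_N}ds\to1$, so $\Delta_N\to0$. By (4),

$$v_N=v_*-\frac{\pi^2\sigma\gamma}{(\gamma L)^2}+\frac{2\pi^2\sigma\gamma\,(C_*+o(1))}{\log^3N}.$$

Since $\gamma L=\log N+3\log\log N$, this is the stated formula. For $c=0$ we have $a=1$ and $\beta=0$, so (5) and (8) give the stated value of $C_*$. ∎

### Proof of Theorem 2

By Lemma 7(ii), Proposition 8 applies at every time $\hat t$ with $t\ge0$. At $t=0$ the statements about labels hold because $u^j=p_0^ju$.

By Lemma 5 and the strict monotonicity of $U_1$, the difference $R(\hat t)-X(\hat t)$ converges to a constant that does not depend on $t$. The label frequencies at $R(\hat t)$ equal $p_N(\hat t)+o(1)$. Since $\Delta_N\to0$, it suffices to prove convergence of

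$$\mathsf Y_N(t)=\big(\gamma(X(\hat t)-X(T_N))-C_*t,\ p_N(\hat t)\big).$$

Let $G(x,p)=e^{\mathrm ikx}(p\cdot\theta)^{\mathrm ik}$. The substitution $s=z/(1-z)$ gives

$$\frac{\mathcal BG}G=\int_0^\infty\Big[\sum_jp^j(1+s\rho_j)^{\mathrm ik}-1-\mathrm ik\log(1+s)\Big]\frac{ds}{s^2}.$$

Integration by parts, followed by Dirichlet's formula for $\Gamma'/\Gamma$ and by Frullani's integral respectively, gives

$$
\begin{aligned}
\int_0^\infty\big[(1+s\rho)^{\mathrm ik}-1-\mathrm ik\log(1+s\rho)\big]\frac{ds}{s^2}&=-\mathrm ik\rho\Big(\gamma_E+\frac{\Gamma'}\Gamma(1-\mathrm ik)\Big),\\
\int_0^\infty\big[\log(1+s\rho)-\rho\log(1+s)\big]\frac{ds}{s^2}&=-\rho\log\rho.
\end{aligned}
$$

Since $\sum_jp^j\rho_j=1$, it follows that

$$\mathcal BG=-\mathrm ik\,G\Big[\gamma_E+\frac{\Gamma'}\Gamma(1-\mathrm ik)+\sum_jp^j\rho_j\log\rho_j\Big].$$

Compare this with (20) and (21). The term $C_*$ is removed by the centring in $\mathsf Y_N$, and non-quiet times are negligible by Lemma 4. By dominated convergence, for $0\le s<t$,

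$$
E\Big[G(\mathsf Y_N(t))-G(\mathsf Y_N(s))-\int_s^t\mathcal BG(\mathsf Y_N(t'))\,dt'\ \Big|\ \mathcal F_{\hat s}\Big]\to0\quad\text{in }L^1.\tag{23}
$$

Property (23) is preserved by linear combinations and by uniform limits of the pair $(G,\mathcal BG)$. We may therefore differentiate repeatedly in $\theta$ at $(1,\dots,1)$. For $k\ne0$, this proves (23) for $G=e^{\mathrm ikx}P(p)$, with $P$ any polynomial.

For fixed $k$ and a fixed bound on the degree, these functions form a finite-dimensional space. The operator $\mathcal B$ preserves this space, because $\sum_jp^j=1$. Gronwall's inequality applied to (23) gives

$$E[G(\mathsf Y_N(t))\mid\mathcal F_{\hat s}]-(e^{(t-s)\mathcal B}G)(\mathsf Y_N(s))\to0\quad\text{in }L^1.$$

Now take times $t_1<\dots<t_l$ and functions $G_b=e^{\mathrm ik_bx}P_b(p)$. Conditioning successively shows that

$$E\prod_bG_b(\mathsf Y_N(t_b))\to E\prod_bG_b(\mathsf X_{t_b},p_{t_b})$$

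whenever none of the sums $k_b+\dots+k_l$ vanishes. This covers almost every $(k_1,\dots,k_l)$. Almost everywhere convergence to a characteristic function suffices in Lévy's continuity theorem, and polynomials are dense in the continuous functions on the simplex. The finite-dimensional distributions therefore converge. ∎
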